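# The Itzykson–Zuber–Harish Chandra integral at arbitrary coupling: exact solution and topological expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the large $N$ limit of the Itzykson–Zuber–Harish Chandra integral for two matrices of full rank. For every Dyson index $\beta>0$, the free energy is given by a static transport problem, whose solution is the square of a Cauchy kernel. For regular spectra, a phase transition occurs if and only if the two spectra have a gap at the same filling fraction. For $\beta=2$, under a mild bound on the level spacings, we prove the complete expansion in powers of $1/N^2$ at every real coupling.

## 1. Introduction

Zinn-Justin's rules for adding and multiplying random matrices in an external field [1] rest on the integral [2]

$$I_N(t)=\int_{U(N)}e^{Nt\,{\rm tr}\,AUBU^\dagger}dU=\Big(\prod_{k<N}k!\Big)\frac{\det[e^{Nta_ib_j}]}{\Delta(Nta)\,\Delta(b)},\tag{1}$$

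where $a_i,b_j$ are the eigenvalues of the hermitean matrices $A,B$. The additive quantity is a logarithmic derivative of (1), and a character is the same determinant. The argument of [1] takes for granted that (1) has an analytic large $N$ limit, and it stops at leading order.

The limit was described by Matytsin [3] through a boundary value problem for the Euler equation. This was proved by Guionnet and Zeitouni [4] and by Guionnet [5], and extended to Bessel functions in [6]. At small $t$ much more is known: the limit is a series governed by the dispersionless Toda hierarchy [7], and there is an expansion in $1/N^2$ [8].

These results have limitations. Matytsin's problem has been solved only in examples or numerically [9]. Phase transitions are known in particular cases [10], without a general criterion. The proofs of the expansion need small coupling. We address these three points here.

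Let $\mu,\nu$ be compactly supported probability measures, with quantile functions $a(u),b(v)$ on $[0,1]$. A *coupling* is a density $C\ge0$ on $[0,1]^2$ with uniform marginals. For a function $\varphi$ of two variables, $\varphi_1,\dots,\varphi_4$ denote its values at $(u,v),(\tilde u,v),(\tilde u,\tilde v),(u,\tilde v)$, and $\square\varphi=\varphi_1-\varphi_2+\varphi_3-\varphi_4$. We call $\varphi$ *split* if $\square\varphi=0$, that is, if it is a function of $u$ plus a function of $v$. With $W=\sqrt{C_1C_2C_3C_4}$, define

$$\mathcal E(t)=\sup_C\Big\{t\iint a(u)b(v)\,C-\frac12+\frac12\int_{[0,1]^4}W\Big\},\qquad F(t)=\int_0^t\mathcal E(t')\frac{dt'}{t'}.\tag{2}$$

Let $I_N^\beta(t)$ be the multivariate Bessel function, recalled in section 2. For $\beta=1,2,4$ it is the integral of $e^{\frac\beta2Nt\,{\rm tr}AUBU^\dagger}$ over the orthogonal, unitary or symplectic group.

**Theorem 1.** *Let $\beta>0$ and $t\geq0$. If the spectra are uniformly bounded and their empirical measures $\mu_A,\mu_B$ tend to $\mu,\nu$, then $N^{-2}\log I^\beta_N(t)\to\frac\beta2F(t)$.*

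Affine maps of $A$ and $B$ only rescale $t$ and produce an explicit factor. So for the other results we take $t\ge0$, and assume that both supports have convex hull $[0,1]$. We look for $C^2$ maps $s,r:[0,1]\to(-1,1)$, with positive derivatives, such that

$$\omega(a,b)=\frac1t\,\frac{s'(a)\,r'(b)}{(1-s(a)r(b))^2}\quad\text{satisfies}\quad\int\omega(a,b)\,\nu(db)=\int\omega(a,b)\,\mu(da)=1\tag{3}$$

for all $a,b\in[0,1]$. Applying one Möbius map to both $s$ and $1/r$ leaves $\omega$ unchanged. We use this to *normalize* the solution, so that $s$ and $r$ both map onto an interval $[-\varrho,\varrho]$ with $\varrho<1$. At $t=0$ we set $\omega=1$.

For intervals $I=[x,x']$ and $J=[y,y']$ in $[0,1]$, put
$$d(I,J)=\max\big(\mu[0,x'],\nu[0,y']\big)-\min\big(\mu[0,x),\nu[0,y)\big).$$
We shall use the following condition:

> (R) For every $\varepsilon>0$ there is $\delta>0$ such that $|I||J|\le\varepsilon\, d(I,J)$ whenever $|I|,|J|\le\delta$.

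Note that $d(I,J)\ge\max(\mu(I),\nu(J))$. Hence (R) holds for arbitrary $\mu$ if $\nu$ has a density bounded below. It also holds if $\mu(I)\ge c|I|^{1+\kappa}$ and $\nu(J)\ge c|J|^{1+\tilde\kappa}$ with $\kappa\tilde\kappa<1$. We say that there is a *common gap* if $a(u)$ and $b(u)$ jump at the same point of $(0,1)$.

**Theorem 2.**

*(i) For $t>0$, (3) has at most one normalized solution. If it has one, then $C=\omega(a(u),b(v))$ attains the supremum in (2), and $F$ is analytic near $t$.*

*(ii) Under (R), the solution exists for all $t$, and $F$ is analytic on $[0,\infty)$.*

*(iii) Suppose that both measures are finitely supported. Alternatively, suppose that each lives on finitely many disjoint closed intervals, with a density that is continuous, positive inside, and vanishes like a square root at the ends. Then $F$ is analytic on $(0,\infty)$ if and only if there is no common gap.*

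**Theorem 3.** *Fix $p>2$, $K,T>0$ and $g_0\geq0$. Let $0=a_1\le\dots\le a_N=1$ satisfy*
$$\frac1N\sum_i\big(N(a_{i+1}-a_i)\big)^p\le K,\tag{4}$$
*and let the $b_j$ satisfy the same conditions. Then, as $N\to\infty$, uniformly in $A$, $B$ and $0\le t\le T$,*
$$\log I_N(t)=\sum_{g=0}^{g_0}N^{2-2g}F_g(t;\mu_A,\mu_B)+O(N^{-2g_0}).\tag{5}$$
*Here $F_0=F$. The $F_g$ depend only on $t$ and on the two measures. They are analytic in $t$, and are uniformly bounded together with each of their $t$-derivatives.*

Condition (4) holds, for instance, for the quantiles of any one-cut density that is continuous, positive inside, and has square root edges.

In section 2 we derive (2) from a shuffling process. In section 3 we solve its saddle point equation, and in section 4 we follow the solution as $t$ grows. Sections 5 and 6 prove Theorem 3, and section 7 concludes.

## 2. Shuffling the eigenvalues

Put $k=\beta/2$. The Dunkl kernel $E(x,y)$ is the entire function on $\mathbb C^N\times\mathbb C^N$ such that $E(0,y)=1$ and

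$$\partial_{x_i}E(x,y)+k\sum_{j\ne i}\frac{E(x,y)-E((ij)x,y)}{x_i-x_j}=y_iE(x,y).$$

It is invariant under simultaneous permutations of $x$ and $y$. Its average over the permutations of $y$ is the Bessel function, which for $\beta=1,2,4$ is the corresponding group integral [11]. Thus $I^\beta_N(t)$ is the average over $\sigma\in S_N$ of $\Psi_t(\sigma)=E(kNt\,a,\sigma b)$.

Multiplying the equation by $x_i$ and summing over $i$, as in [12], we get $\Psi_0=1$ and

$$t\partial_t\Psi_t=kL_t\Psi_t,\qquad L_t\psi(\sigma)=Nt\sum_ia_ib_{\sigma(i)}\,\psi(\sigma)+\sum_{i<j}\big[\psi(\sigma\circ(ij))-\psi(\sigma)\big].\tag{6}$$

The operator $L_t$ is symmetric, has nonnegative off-diagonal entries, and does not involve $\beta$. Its largest eigenvalue $\lambda_N(t)$ is $O(N^2t)$. We claim that

$$\log I_N^\beta(t)=k\int_0^t\lambda_N(t')\frac{dt'}{t'}+o(N^2).$$

For the upper bound, differentiate the $L^2$ norm of $\Psi_t$.

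For the lower bound, the minimum principle first gives $\Psi_t\ge e^{-O(N^2t)}$, which we use up to a small time $t_0$. Next let $\psi>0$ be the top eigenvector of $L_t$. The eigenvalue equation gives $\psi(\sigma\circ(ij))\le O(N^2)\psi(\sigma)$, so that $\max\psi/\min\psi\le e^{O(N\log N)}$. Between the times $t$ and $e^ht$, the operator changes by a diagonal term of size $O(N^2h)$. Comparison with $\psi$ therefore gives

$$\min\Psi_{e^ht}\ge\exp\big(kh\lambda_N(t)-O(N^2h^2)-O(N\log N)\big)\min\Psi_t.$$

The claim follows on iterating, and letting $N\to\infty$, then $h\to0$, then $t_0\to0$.

It remains to show that $N^{-2}\lambda_N\to\mathcal E$. Both quantities are uniformly Lipschitz in the quantile functions for the $L^2$ norm. We may therefore assume that $A$ and $B$ have a fixed number of distinct eigenvalues.

Averaging $C$ over the resulting blocks increases $\int W$, by the Cauchy–Schwarz inequality applied to $\sqrt{C_1C_3}$ and $\sqrt{C_2C_4}$. So (2) becomes the maximum of

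$$t\sum a_ib_j\pi_{ij}+\frac12\sum_{i,j,k,l}\Big(\sqrt{\pi_{ij}\pi_{kl}\pi_{il}\pi_{kj}}-\pi_{ij}\pi_{kl}\Big)\tag{7}$$

over tables $\pi\geq0$ with marginals $\mu,\nu$.

The eigenvector $\psi$ is unique, so it depends only on the table $n_{ij}$ which counts the pairings of the value $a_i$ with the value $b_j$. Use the orthonormal basis of normalized indicator functions of tables. The entry of $L_t$ which moves two units from $(i,j),(k,l)$ to $(i,l),(k,j)$ is $\sqrt{n_{ij}n_{kl}(n_{il}+1)(n_{kj}+1)}$. Hence the row sum at $n$ is $N^2$ times (7) evaluated at $n/N$, up to $O(N^{3/2})$.

The largest row sum bounds $\lambda_N$ from above. For the matching lower bound, take as trial vector the sum of the basis vectors within distance $\sqrt N$ of $N\pi$, where $\pi$ is any positive table. This proves Theorem 1.

## 3. Solving the saddle point equation

In this section $t>0$, and $P$ is a continuous positive kernel on ${\rm supp}\,\mu\times{\rm supp}\,\nu$ such that $C=P^2$ has both marginals equal to one. We regard $P$ as an operator $L^2(\nu)\to L^2(\mu)$, and put $S=PP^T$ and $\tilde S=P^TP$. The saddle point equation of (2) says that

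$$tab+\frac{(PP^TP)(a,b)}{P(a,b)}\quad\text{is split.}\tag{8}$$

A second equation will come out of section 5:

$$\frac1{P_2P_4}-\frac1{P_1P_3}=\frac{t\,(a-\tilde a)(b-\tilde b)}{S(a,\tilde a)\,\tilde S(b,\tilde b)}.\tag{9}$$

We shall also use the operator

$$\mathcal M\theta=\frac1C\iint W\,\square\theta\;\mu(d\tilde a)\nu(d\tilde b),\qquad\langle\theta,\mathcal M\theta\rangle_{L^2(C)}=\frac14\int W|\square\theta|^2.$$

Its kernel consists exactly of the split functions.

**Lemma 1.** *If $P$ satisfies (8) or (9), then $P^2$ is the restriction of $\omega$ for a solution of (3).*

*Proof.* We first show that $1/P$ has rank two. Under (9), its matrix of $2\times2$ minors has rank one, which gives the claim.

Assume (8), and write it as $SP=\lambda P+P\kappa-t\,aPb$, where functions act by multiplication. Put $R=tPbP^T$. Multiplying by $P^T$ on the right and taking the antisymmetric part gives $[\lambda,S]=[a,R]$. For a smooth function $\phi(a)$, define

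$$\Gamma(a,\tilde a)=\frac{\phi(a)-\phi(\tilde a)}{a-\tilde a}S(a,\tilde a),\qquad Z=t\,\phi Pb+\Gamma P.$$

(This $Z$ is the gradient of one of the commuting Hamiltonians of [13].) Then $[a,\Gamma]=[\phi,S]$ and $[\lambda,\Gamma]=[\phi,R]$.

Let $\theta=Z/P$. By (8), the pointwise product of $P$ and $\mathcal M\theta$ is

$$\lambda Z+Z\kappa-t\,aZb-SZ+PZ^TP-Z\tilde S.$$

The first term of $Z$ contributes $t[\phi,S]Pb-[\phi,R]P$. The second contributes $[\lambda,\Gamma]P-t[a,\Gamma]Pb$. These cancel, so $\theta$ is split.

Now write $\square\theta=0$ on two given rows, for all $\phi$ vanishing near those rows. We find that, for each fixed $\tilde a$, the function

$$\frac{S(a,\tilde a)}{\tilde a-a}\,\frac{P(\tilde a,b)}{P(a,b)}\qquad(a\ne\tilde a)$$

is split in $(a,b)$. So all rows of $1/P$ lie in one plane. Rank one would mean $P=1$, which contradicts (8).

Thus $1/P$ is a positive pairing between two compact sets of plane vectors. Choose a cone which contains the first set in its interior, and whose dual contains the second set in its interior. In coordinates in which it is the light cone,

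$$P(a,b)=\frac{f(a)g(b)}{1-s(a)r(b)},\qquad f,g>0,\quad|s|,|r|<1.$$

Define two increasing functions on $(-1,1)$:

$$X(w)=\int\frac{w\,g^2}{1-wr}\,d\nu,\qquad Y(z)=\int\frac{z\,f^2}{1-zs}\,d\mu.$$

Writing $\tilde s=s(\tilde a)$ and so on, we have $(s-\tilde s)S(a,\tilde a)=f\tilde f\,(X(s)-X(\tilde s))$, and likewise for $\tilde S$. It follows that $PP^TP/P+X(s)Y(r)$ is split. Also, the left side of (9) equals $(s-\tilde s)(r-\tilde r)/(f\tilde fg\tilde g)$. So both (8) and (9) reduce to

$$\big(X(s)-X(\tilde s)\big)\big(Y(r)-Y(\tilde r)\big)=t(a-\tilde a)(b-\tilde b).$$

Hence $X(s(a))-c_1a$ and $Y(r(b))-c_2b$ are constant, with $c_1c_2=t$. Changing the signs of $s$ and $r$ if necessary, we have $c_1,c_2>0$. These relations extend $s$ and $r$ to increasing analytic functions on $[0,1]$.

The marginal conditions read $f^2X'(s)=g^2Y'(r)=1$, so that $f^2=s'/c_1$ and $g^2=r'/c_2$. The identities $X'(s)s'=c_1$ and $Y'(r)r'=c_2$ are then (3). ∎

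*Remarks:*

1) The lemma has an infinitesimal version. Suppose that $P+\delta\dot P$, with $\dot P$ continuous, satisfies (8) and the marginal conditions modulo $\delta^2$. Then it comes from a solution of (3) modulo $\delta^2$.

Indeed, the computations above hold over $\mathbb R[\delta]/(\delta^2)$. Since $\mathcal M$ kills split functions for every $P$, the relation $\mathcal M\theta=0$ makes $\theta$ split order by order. So the $3\times3$ minors of the reciprocal kernel vanish modulo $\delta^2$, while some $2\times2$ minor is invertible. This provides first order deformations of $f,g,s,r$, and the rest of the proof applies to them.

2) The relation $s(a)r(b)=1$, continued to complex arguments, defines two mutually inverse functions $b(a)$ and $a(b)$. By (3), $t\,b(a)$ and $t\,a(b)$ have the same cuts as the resolvents of $\mu$ and $\nu$. This is the functional inversion used in [1,3], and at small $t$ it is the structure found in [7].

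## 4. Increasing the coupling

**Lemma 2.** *Every first order deformation of a normalized solution of (3), at fixed $t>0$, is induced by a Möbius map.*

*Proof.* Define $X$ and $Y$ as above, with $f^2=s'$ and $g^2=r'$. Then (3) says that $X(s(a))-ta$ and $Y(r(b))-tb$ are constant.

Both $X$ and $Y$ are holomorphic in the disc of radius $1/\varrho$, and their derivatives do not vanish there. Indeed $[-\varrho,\varrho]$ subtends an acute angle from $1/w$, so the numbers $(1-wr)^{-2}$ lie in an open half-plane.

Denote the deformation by a dot. There are constants $c,\tilde c$ such that $\dot s=\eta(s)$ and $\dot r=\tilde\eta(r)$, where $\eta=(c-\dot X)/X'$ and $\tilde\eta=(\tilde c-\dot Y)/Y'$ are holomorphic in the disc. Varying $Y(1/w)=\int s'\,d\mu/(w-s)$, we obtain

$$w^{-2}Y'(1/w)\big[\eta(w)+w^2\tilde\eta(1/w)\big]=\tilde c+\int\frac{\eta(w)-\eta(s)-\eta'(s)(w-s)}{(w-s)^2}\,s'\,d\mu.$$

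Let $\Omega(w)$ be $X'(w)$ times the left side. The right side shows that $\Omega$ is holomorphic for $|w|<1/\varrho$. By symmetry, $w^2\Omega(w)$ is holomorphic for $|w|>\varrho$, including at infinity. Hence $\Omega=0$. So $\eta(w)=-w^2\tilde\eta(1/w)$, and $\eta$ is a polynomial of degree at most two. ∎

**Lemma 3.** *Under (R), $\varrho$ stays away from $1$ for $t\le T$.*

*Proof.* Write $s=\tanh\xi$ and $r=\tanh\zeta$, with $\xi,\zeta:[0,1]\to[-\ell,\ell]$. Then $t\omega=\xi'\zeta'\,{\rm sech}^2(\xi-\zeta)$. By (3), the derivatives $\alpha,\tilde\alpha$ of the inverse functions of $\xi,\zeta$ satisfy

$$t\alpha(x)=\int{\rm sech}^2(x-\zeta)\,\zeta'\,d\nu,\qquad t\tilde\alpha(x)=\int{\rm sech}^2(x-\xi)\,\xi'\,d\mu.$$

In particular $\log\alpha$ and $\log\tilde\alpha$ are 2-Lipschitz.

Take a window $[x,x+1]\subset[-\ell,\ell]$, and let $I,J$ be its preimages under $\xi,\zeta$. Then $|I|\asymp\alpha(x)$ and $|J|\asymp\tilde\alpha(x)$. The number $d(I,J)$ is at most the $\omega\,d\mu\,d\nu$-measure of the set where the segment between $\xi$ and $\zeta$ meets the window. On this set,
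$${\rm sech}^2(\xi-\zeta)\le O(1)\,{\rm sech}^2(\xi-x)\,{\rm sech}^2(\zeta-x).$$
Therefore $d(I,J)\le O(t)\,|I||J|$.

By (R), there is $\delta=\delta(T)$ such that every window has $|I|>\delta$ or $|J|>\delta$. So there are at most $2/\delta$ disjoint windows, and $\ell$ is bounded. ∎

**Existence.** Put $s=\varrho\hat s$, $r=\varrho\hat r$ and $\tau=\varrho^2$. Then (3) becomes

$$\hat s'\int\frac{\hat r'\,d\nu}{(1-\tau\hat s\hat r)^2}=\lambda_1,\qquad\hat r'\int\frac{\hat s'\,d\mu}{(1-\tau\hat s\hat r)^2}=\lambda_2,\qquad\tau\lambda_1=t.\tag{10}$$

The unknowns are $\tau,\lambda_1,\lambda_2$, and $\hat s,\hat r\in C^2[0,1]$ with end values $\pm1$. Integration gives $\lambda_1=\lambda_2$. The equations define an analytic map into $C^1\times C^1\times\mathbb R$. This map and its derivative are continuous in $\mu,\nu$ for the weak topology.

Up to a compact operator, the linearization multiplies the variations of $\hat s'$ and $\hat r'$ by positive functions. The end values impose two conditions, there are three scalar unknowns, and there is one scalar equation. So the linearization is Fredholm of index zero.

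It is also injective. For $t>0$, Lemma 2 gives $\dot s=c_0+c_1s+c_2s^2$ and $\dot r=-c_0r^2-c_1r-c_2$. The normalization then forces $c_1=0$ and $c_0+c_2\varrho^2=c_0\varrho^2+c_2=0$, so all three constants vanish. For $t=0$, the only solution has $\tau=0$ and $\hat s,\hat r$ affine, and injectivity is immediate.

By the implicit function theorem, *every solution continues locally uniquely, analytically in $t$ and continuously in $(\mu,\nu)$.*

Now assume (R). By Lemma 3, the kernel in (10) is bounded above and below for $t\le T$. Hence $\hat s',\hat r',\lambda_i\asymp1$, and differentiating (10) bounds the higher derivatives. The set of solutions over $[0,T]$ is therefore a compact covering of $[0,T]$, with one point over $t=0$. So there is exactly one solution for each $t$, and it is analytic in $t$.

**Identification.** Call $(\mu,\nu)$ *generic* if both measures are finitely supported, and no proper nonempty partial sum of the masses of $\mu$ equals one for $\nu$. Such a pair satisfies (R).

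For a generic pair, let $\pi$ maximize (7), and let $P^2$ be its density. If $P$ vanished at a point where $PP^TP>0$, then replacing $\pi$ by $(1-\varepsilon)\pi+\varepsilon\,\mu\otimes\nu$ would gain a term of order $\sqrt\varepsilon$ and lose only $O(\varepsilon)$. So the support of $\pi$ is a union of rectangles with disjoint sides. By genericity there is only one rectangle. Thus $P>0$ and (8) holds. By Lemma 1, the maximizer is the unique solution of (3).

Any pair $(\mu,\nu)$ is a limit of generic pairs, and any solution of (3) is the limit of their solutions, by local continuation. It is therefore unique, and it attains the supremum. This proves (i) and (ii).

**Gaps.** In the setting of (iii), absence of a common gap implies (R). For finitely supported measures, $d(I,J)$ is bounded below. For densities, only small $d(I,J)$ matters, and then $I$ and $J$ lie near the same quantile. Near the quantiles $0$ and $1$ we are in the case $\kappa=\tilde\kappa=1/2$. Near any other quantile, one of the two densities is bounded below.

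Conversely, let $a$ and $b$ jump by $\gamma$ and $\tilde\gamma$ at $u_0$. This point cuts the square into four blocks. A coupling gives the same mass $\varepsilon$ to both off-diagonal blocks. Pair these two masses independently and exchange their second coordinates. The new coupling is block diagonal, and the first term of (2) has increased by at least $t\gamma\tilde\gamma\varepsilon$.

Next, expand $\int W={\rm tr}(PP^T)^2$ in the diagonal and off-diagonal parts of $P=\sqrt C$. Only terms with an even number of off-diagonal factors survive. Bounding them by Hilbert–Schmidt norms shows that the last term of (2) has decreased by at most $6\varepsilon$. So block diagonal couplings suffice once $t\gamma\tilde\gamma>6$.

Cut in this way at all common gaps. We obtain pieces of masses $w_m$ such that, for large $t$,

$$\mathcal E(t)=\sum_mw_m^2\,\mathcal E_m(t/w_m)-\frac12\Big(1-\sum_mw_m^2\Big).$$

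Here $\mathcal E_m$ is (2) for the $m$-th pair of pieces, rescaled to probability measures. Each $\mathcal E_m$ is analytic on $[0,\infty)$: by (ii), or because it is linear when a piece is a point mass. The right side is negative at $t=0$, whereas $\mathcal E(0)=0$. So $\mathcal E$ cannot be analytic on $(0,\infty)$. This proves (iii).

*Remark:* If $A$ and $B$ both have eigenvalues $\pm1$ with equal weights, (7) gives $\mathcal E=t^2$ for $t\le1/2$ and $\mathcal E=t-1/4$ for $t\ge1/2$. This is a third order transition of $F$.

## 5. Adding and removing eigenvalues

We now take $\beta=2$. We shall find an exact finite $N$ version of (8), and show that its solution is close to $\omega$.

**Exact identities.** For the moment, absorb the factor $Nt$ into $A$. For lists $A,B$ of equal length $n$, put $E_{ij}=e^{a_ib_j}$ and $\mathcal I=\det E/(\Delta(a)\Delta(b))$. By (1), $\mathcal I$ extends to a smooth positive function of all real lists. It is therefore enough to check identities for distinct eigenvalues.

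For $\xi=(x,y)$, let $\mathcal I(+\xi)$ denote the value of $\mathcal I$ after $x$ is added to $A$ and $y$ to $B$. If these points are present, $\mathcal I(-\xi)$ is the value after they are removed. Define

$$P_{ij}=\frac{\mathcal I(+(a_i,b_j))}{\mathcal I},\qquad Q_{ij}=\frac{\mathcal I(-(a_i,b_j))}{\mathcal I},\qquad\pi_{ij}=P_{ij}Q_{ij}.$$

All these numbers are positive. Let $A,B$ also denote the diagonal matrices, and put $Z=EBE^{-1}$ and $G=[A,Z]$. The Schur complement and cofactor formulae give

$$P_{ij}=\frac{\hat P_{ij}}{\alpha_i\tilde\alpha_j},\qquad Q_{ij}=\alpha_i\tilde\alpha_j\hat Q_{ij},\qquad\hat P=(1+G)E,\qquad\hat Q=(E^{-1})^T,$$

where $\alpha_i=\prod_{k\ne i}(a_i-a_k)$ and $\tilde\alpha_j=\prod_{l\ne j}(b_j-b_l)$.

Since $\hat P\hat Q^T=1+G$ has unit diagonal, the rows of $\pi$ sum to one. By symmetry, so do its columns. Cramer's rule shows moreover that $(PQ^T)_{ik}$ is the factor by which $\mathcal I$ changes when $a_k$ is replaced by $a_i$. The same holds for $(P^TQ)_{jl}$ when $b_l$ is replaced by $b_j$.

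For $\zeta=(\tilde x,\tilde y)$, the Desnanot–Jacobi identity reads

$$(x-\tilde x)(y-\tilde y)\,\mathcal I(+\xi+\zeta)\,\mathcal I=\mathcal I(+\xi)\,\mathcal I(+\zeta)-\mathcal I(+(x,\tilde y))\,\mathcal I(+(\tilde x,y)).\tag{11}$$

Letting $\zeta\to\xi$, we see that $\partial_x\partial_y\log\mathcal I(+\xi)$ is the entry of $\pi$ at $\xi$ for the enlarged lists.

Take $\xi=(a_i,b_j)$ and $\zeta=(a_k,b_l)$ in different rows and columns. Let $\rho^\pm_{\xi\zeta}$ be the factor by which $\pi_\zeta$ changes when $\xi$ is duplicated or removed, respectively. Applying (11) to the given lists, and to the lists with $\zeta$ removed, we get

$$\rho^+_{\xi\zeta}=\Big(1-\frac{P_{il}P_{kj}}{P_{ij}P_{kl}}\Big)\Big(1+\frac{(PQ^T)_{ik}(P^TQ)_{jl}}{(a_i-a_k)(b_j-b_l)P_{ij}Q_{kl}}\Big).\tag{12}$$

Finally, let $D$ generate the dilations of $A$. We have $DE=AEB$, $DZ=GZ$ and $DG=G+[A,G]Z+G^2$. Therefore

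$$D\hat P=A\hat PB+\hat P\hat Q^T\hat P-\hat P,\qquad-D\hat Q=A\hat QB+\hat Q\hat P^T\hat Q-\hat Q.$$

This is an isomonodromic system of the type studied in [13]. Since ${\rm tr}\,AGZ=-\frac12{\rm tr}\,G^2$, we also have

$$D\log\mathcal I={\rm tr}\,AZ-\tbinom n2=\sum a_ib_j\pi_{ij}+\tfrac12{\rm tr}(PQ^T)^2-\tfrac12n^2.$$

Now restore the factor $Nt$, and view matrices as step functions on the unit square. Let $\Pi$ be the projection which subtracts row and column means. Put $C=n\pi$ and $\theta=\frac12\Pi\log(P/Q)$. For $n=N$, the last two displays become

$$\frac tN\partial_tC=-2\iint W\sinh\square\theta,\qquad\frac tN\partial_t\theta=\Pi\Big[tab+\frac1C\iint W\cosh\square\theta\Big],\tag{13}$$

where the integrals are over $(\tilde u,\tilde v)$, and

$$\frac t{N^2}\partial_t\log I_N=H(C,\theta):=t\iint ab\,C-\frac12+\frac12\int W\cosh\square\theta.\tag{14}$$

These equations are exact.

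**A priori bounds.** Let $A,B$ be as in Theorem 3, and let $t\le T+1$. A *move* inserts a point of $[0,1]$ into each list, or deletes a point from each. Let $\mathcal N_d$ be the set of pairs of lists reached in at most $d$ moves, and put $d_N=\sqrt{\log N}$.

**Lemma 4.** *Uniformly on $\mathcal N_{d_N/3}$, the functions $\log C$ and $\theta$ are bounded and Lipschitz in $(a,b)$, with constants $O(t)$.*

*Proof.* Let $M_d\le N$ be the supremum of the entries of $N\pi$ over $\mathcal N_d$.

Consider a cell $[a_i,a_{i+1}]\times[b_j,b_{j+1}]$ of a pair in $\mathcal N_d$. On this cell, each of $\square\log P$ and $\square\log Q$ is the integral of $tN\pi_{(x,y)}$ with respect to $dx\,dy$. For $P$, this entry is computed after inserting $(x,y)$. For $Q$, the two points bounding the cell in each list are deleted first. In both cases we stay in $\mathcal N_{d+3}$.

In particular, $\pi_{ij}\pi_{kl}\le\pi_{il}\pi_{kj}$ whenever $(k-i)(l-j)\le0$. Summing over $(k,l)$ in such a quadrant, we see that $\pi_{ij}$ times the mass of the quadrant is at most one. One of the two quadrants has mass at least $|i-j|+1$, so

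$$\pi_{ij}\le\frac1{|i-j|+1}.\tag{15}$$

Fix a small $h>0$, and let $L=\lfloor hN/2\rfloor$. By (15) and reflection, it is enough to bound $\pi_{ij}$ for $i,j\le n-L$. If one of the two quadrants has mass at least $L/2$, then $\pi_{ij}\le2/L$.

Otherwise, restrict $\pi$ to $\{k\ge i,\ l\ge j\}$. Its first $L$ rows have mass at least $L/2$, and so do its first $L$ columns. Since $\square\log\pi\ge0$ on every cell, the $L\times L$ box which they determine has mass at least $L^2/4n$. Summing over this box gives

$$N\pi_{ij}\le O(h^{-2})\,e^{\Sigma},$$

where $\Sigma$ is the total of $\square\log\pi$ over the box.

Put $M=\max(M_{d+3},2)$, with $d\le d_N$. Suppose that $x$ lies in the $m$-th spacing of the original list $A$, and $y$ in the $m'$-th spacing of the original list $B$. By (15),

$$N\pi_{(x,y)}\le\min\Big(M,\ \frac N{1+(|m-m'|-O(d_N))_+}\Big).$$

As a function of $m-m'$, this bound has $\ell^1$ norm $O(N\log M+Md_N)$. Each side of the box meets at most $hN$ original spacings. By (4) and Hölder's inequality, the sum of their squares is $O(h^{1-2/p}/N)$. For $h$ small enough, Young's convolution inequality therefore gives $\Sigma\le\frac12(\log M+Md_N/N)$. Hence

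$$M_d\le O(1)\,M^{1/2}e^{Md_N/2N}.$$

One application lowers the bound from $N$ to $N^{3/4}$. After $O(\log\log N)=o(d_N)$ further applications, it is $O(1)$.

Consequently $\square\log P$ and $\square\log Q$ are $O(t\,|a-\tilde a||b-\tilde b|)$. This gives the claim for $\theta$. The difference of two rows of $\log C$ has oscillation $O(t|a-\tilde a|)$, and it takes both signs because the rows have equal sums. The same holds for columns, which gives the claim for $\log C$. ∎

**Convergence.** By (4), any sequence of pairs $(A,B)$ has a subsequence whose quantile functions converge uniformly. The limits are Hölder continuous with exponent $1-1/p>1/2$. So the limiting measures $\mu,\nu$ have support $[0,1]$ and satisfy (R). We work along such a subsequence from now on, and write $\omega_t$ for the solution of (3) for $\mu,\nu$.

**Lemma 5.** *$C-\omega_t\to0$ and $\theta\to0$, uniformly on the square and in $0<t\le T+1$.*

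*Proof.* It is enough to consider a convergent sequence of values of $t$. If its limit is zero, Lemma 4 applies. So let the limit be $t>0$, and write $\omega=\omega_t$. We use a minimum principle for

$$\mathcal L=\frac1{n^2}\sum_{i,j}\omega(a_i,b_j)\log(n\pi_{ij}).$$

By Lemma 4, $|\mathcal L|\le c_0$ on $\mathcal N_{d_N/3}$ for some constant $c_0$.

Start from any pair in $\mathcal N_1$. Consider the finite set of pairs reached from it by at most $d_N/5$ duplications or deletions. On this set, minimize $\mathcal L$ plus $20c_0/d_N$ times the number of steps needed. A minimizer needs at most $d_N/10$ steps. So its value of $\mathcal L$ is no larger than that of the starting pair, and one further step lowers $\mathcal L$ by at most $o(1)$. Thus, at the minimizer,

$$\frac1n\sum_\zeta\pi_\zeta\big[\mathcal L(+\zeta)+\mathcal L(-\zeta)-2\mathcal L\big]\ge-o(1).\tag{16}$$

Now $\log\pi_\xi$ is the second difference of $\log\mathcal I$ in the direction $\xi$. Differences commute, so $\rho^+_{\zeta\xi}\rho^-_{\zeta\xi}=\rho^+_{\xi\zeta}\rho^-_{\xi\zeta}$. Since $\pi$ remains doubly stochastic after a step, $\sum_\zeta\pi_\zeta(\rho^\pm_{\xi\zeta}-1)=O(1)$.

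Put $\Lambda(\rho)=\rho-1-\log\rho\ge0$. The left side of (16) then equals

$$-\frac1{n^3}\sum_{\xi,\zeta}\omega(\xi)\,\pi_\zeta\big[\Lambda(\rho^+_{\xi\zeta})+\Lambda(\rho^-_{\xi\zeta})\big]+O(1/N).$$

Here $\xi$ and $\zeta$ lie in different rows and columns; by Lemma 4, all other terms are absorbed in the error. Since $\omega$ and $n\pi$ are bounded below, $\rho^+\to1$ in measure.

By Lemma 4 we can extract uniform limits of $C$ and $\theta$ at the minimizers. Formula (12) is unchanged when $P$ is multiplied, and $Q$ divided, by a function of the row times a function of the column. So we may evaluate it on the kernels $P=\sqrt Ce^\theta$ and $Q=\sqrt Ce^{-\theta}$. In the limit, $\rho^+=1$ becomes

$$\frac1{P_2P_4}-\frac1{P_1P_3}=\frac{t(a-\tilde a)(b-\tilde b)}{(PQ^T)(a,\tilde a)\,(P^TQ)(b,\tilde b)}\,\frac{Q_3}{P_3}.$$

Exchanging $a$ and $\tilde a$ shows that $\theta_3-\theta_4$ does not depend on $\tilde b$. So $\theta$ is split, and hence zero. We are left with (9). Lemma 1 and Theorem 2 now give $C=\omega$.

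It follows that the starting pairs satisfy $\liminf\mathcal L\ge\iint\omega\log\omega\,d\mu\,d\nu$. By the equality case of Gibbs' inequality, they too satisfy $C\to\omega$. The starting pairs were arbitrary, so this holds uniformly on $\mathcal N_1$. Hence $\rho^+\to1$ for the original pair, and the previous paragraph shows that its $\theta$ tends to zero. ∎

## 6. Expanding in $1/N$

Let $\mathcal Z$ be the Banach space of bounded functions on the square with zero marginals. With $\epsilon=1/N$ and $z=(C-1,\theta)\in\mathcal Z^2$, equation (13) reads

$$\epsilon\,t\partial_tz=\mathcal F_t(z).$$

The map $\mathcal F_t$ is analytic where $\inf C>0$. It depends on $t,A,B$ only through the bounded function $t\,a(u)b(v)$. For the limiting quantile functions, it vanishes at $C=\omega_t$, $\theta=0$. Let $\mathcal A_t$ be its derivative there.

**Lemma 6.** *For $t\ge0$, the spectrum of $\mathcal A_t$ does not meet the imaginary axis.*

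*Proof.* Let $\mathcal Z_\omega$ be the orthogonal complement of the split functions in $L^2(\omega)$, and $\Pi_\omega$ the projection onto it. Since $\omega$ is continuous and bounded below, $\Pi_\omega$ preserves bounded functions, and also continuous functions of $(a,b)$.

Write the variation of $C$ as $\omega h$, and represent $\theta$ in $\mathcal Z_\omega$. Then

$$\mathcal A_t(h,\theta)=\big(-2\mathcal M\theta,\ -\tfrac12\mathcal Vh\big),\qquad\mathcal V=\mathcal M-2\Pi_\omega\mathcal K,\qquad\mathcal Kh=\frac1\omega\iint Wh_3.$$

We have $\mathcal M\ge c>0$ on $\mathcal Z_\omega$. The operator $\mathcal K$ is compact, and maps $L^2$ boundedly into the continuous functions of $(a,b)$. In what follows $\zeta$ is purely imaginary.

*Step 1: $\|g\|_\infty\le O(1)\|(\zeta+\mathcal M)g\|_\infty$ for bounded $g\in\mathcal Z_\omega$.* Normalize the right side to one. Positivity of $\mathcal M$ bounds $\|g\|_2$.

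Fix $u$. The terms $g_1-g_4$ in $\mathcal Mg$ define a symmetric operator on the row $g(u,\cdot)$. This operator is bounded below, because the row has mean zero and $W\ge c$. The terms $g_2$ and $g_3$ contribute $O(\|g\|_2)$ in $L^2(dv)$. So every row is bounded in $L^2$, and likewise every column.

The terms $g_2,g_3,g_4$ in $\mathcal Mg$ are now bounded pointwise. The coefficient of $g_1$ has real part bounded below, which proves the estimate.

The operator $\zeta+\mathcal M$ is invertible for large $|\zeta|$. By the method of continuity, it is invertible for all $\zeta$. This holds both on the bounded elements of $\mathcal Z_\omega$ and on those which are continuous functions of $(a,b)$.

*Step 2: $\mathcal V\ge c>0$.* The second variation of (2) at $\omega$ is $-\frac12\langle h,\mathcal Vh\rangle$. So $\mathcal V\ge0$ by Theorem 2. Since $\mathcal V$ is a compact perturbation of $\mathcal M$, it suffices to exclude a kernel. At $t=0$ we have $\mathcal V=1$.

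Let $t>0$ and $\mathcal Vh=0$. By Step 1, $h=2\mathcal M^{-1}\Pi_\omega\mathcal Kh$ is a continuous function of $(a,b)$. The coupling $\omega(1+\delta h)$ satisfies (8) modulo $\delta^2$. By Remark 1 of section 3 and Lemma 2, it comes from a Möbius deformation. Hence $h=0$.

*Step 3.* Suppose that $(\zeta-\mathcal A_t)(h,\theta)=(f,\tilde f)$. Pair the first component with $\theta$ and the second with $h$, and add the real parts. The terms in $\zeta$ cancel. So Step 2 bounds $h$ and $\theta$ in $L^2$, and therefore $\mathcal Kh$ in $L^\infty$. Moreover,

$$(\zeta\pm\mathcal M)(\theta\pm h/2)=\tilde f\pm f/2+\Pi_\omega\mathcal Kh.$$

By Step 1, $h$ and $\theta$ are bounded in $L^\infty$ in terms of $f$ and $\tilde f$, uniformly in $\zeta$. The method of continuity completes the proof. ∎

We can now prove Theorem 3. The passage from convergence to a full expansion is in the spirit of [14].

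By local continuation, (3) is solvable for $(\mu_A,\mu_B)$ on $[0,T+1]$ when $N$ is large, and the solution tends uniformly to $\omega_t$. It gives a zero $z_0(t)$ of $\mathcal F_t$, at which $H=\mathcal E(t;\mu_A,\mu_B)$. The derivative of $\mathcal F_t$ at $z_0$ tends to $\mathcal A_t$ in norm, so it has a uniformly bounded inverse.

We can therefore solve (13) order by order, by a formal series $\sum\epsilon^kz_k(t)$. The $z_k$ depend only on $\mu_A,\mu_B$. They are analytic in $t$, with uniformly bounded derivatives, and they vanish at $t=0$.

The system (13) is invariant under $(\epsilon,\theta)\to(-\epsilon,-\theta)$, and $H$ is even in $\theta$. So substituting the series into $H$ gives an even series $\sum\epsilon^{2g}H_g(t)$, with $H_0=\mathcal E$ and $H_g(0)=0$. We define

$$F_g(t)=\int_0^tH_g(t')\frac{dt'}{t'}.$$

Let $e$ be the difference between the true solution and the series truncated at order $m$. By Lemma 5, $\|e\|=o(1)$ uniformly. In the variable $\sigma=N\log t$, on an interval $|\sigma-\sigma_0|\le\ell$ of fixed length,

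$$\frac{de}{d\sigma}=\mathcal A_{t(\sigma_0)}e+o(\|e\|)+O(\epsilon^{m+1}).$$

By Lemma 6, the space splits into two parts, on which $e^{\sigma\mathcal A_t}$ decays exponentially forwards and backwards respectively. The constants are uniform for $t\in[0,T+1]$, by compactness. Integrate the first part from $\sigma_0-\ell$ and the second from $\sigma_0+\ell$. For $\ell$ large and fixed, and $N$ large, this gives

$$\|e(\sigma_0)\|\le\frac12\sup_{|\sigma-\sigma_0|\le\ell}\|e(\sigma)\|+O(\epsilon^{m+1}).$$

Starting from any $t\le T$, we can iterate this inequality $cN$ times without passing $T+1$. Hence $\|e\|=O(N^{-m-1})$ on $(0,T]$.

Insert this estimate into (14) and integrate from $N^{-m}$ to $t$, which costs a factor $\log N$. The interval $[0,N^{-m}]$ contributes $O(N^{2-m})$ to both sides of (5). Taking $m=2g_0+3$ gives (5) along the subsequence. Every sequence has such a subsequence, so the estimate is uniform. This proves Theorem 3.

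*Remarks:*

1) Replace $t>0$ by $t+\lambda/N$ in (5), and suppose that $\mu_A,\mu_B$ converge. Under the measure tilted as in (1), ${\rm tr}\,AUBU^\dagger-NF'(t;\mu_A,\mu_B)$ then tends in law to a centred Gaussian variable of variance $F''(t;\mu,\nu)$.

2) Let $Nb_j$ be the shifted highest weights of a representation of $GL(N)$. Its normalized character at $e^{tA}$ is $I_N(t)\,\Delta(ta)/\Delta(e^{ta})$. So the three theorems also apply to the characters used in [1] to multiply matrices.

## 7. Conclusion

We have obtained the free energy in the static form (2), its saddle point in the explicit form (3), and the corrections of all orders (5). None of these requires small coupling.

The proofs use two properties of the integral. The first is positivity: of the shuffling process for every $\beta$, and of the matrices $P$ and $Q$ for $\beta=2$. The second is that the two spectra do not become sparse at the same filling fraction, as expressed by (R) and (4). Some hypothesis of this kind is needed, by Theorem 2 (iii).

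We have not described what happens when both spectra have thin edges, with $\kappa\tilde\kappa\ge1$. Nor have we treated the corrections for $\beta\ne2$, or complex $t$. In the last case positivity is lost, and a new idea seems necessary.

## References

[1] P. Zinn-Justin, *Adding and multiplying random matrices: a generalization of Voiculescu's formulae*, math-ph/9810010.

[2] Harish-Chandra, Amer. J. Math. 79 (1957), 87; C. Itzykson and J.-B. Zuber, J. Math. Phys. 21 (1980), 411.

[3] A. Matytsin, Nucl. Phys. B411 (1994), 805.

[4] A. Guionnet and O. Zeitouni, *Large deviations asymptotics for spherical integrals*, J. Funct. Anal. 188 (2002), 461.

[5] A. Guionnet, *First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models*, math/0211131.

[6] J. Huang and C. McSwiggen, *Asymptotics of generalized Bessel functions and weight multiplicities via large deviations of radial Dunkl processes*, Probab. Theory Relat. Fields (2024).

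[7] P. Zinn-Justin, Nucl. Phys. B634 (2002), 417; P. Zinn-Justin and J.-B. Zuber, J. Phys. A36 (2003), 3173.

[8] B. Collins, A. Guionnet and E. Maurel-Segala, Adv. Math. 222 (2009), 172; A. Guionnet and J. Novak, J. Funct. Anal. 268 (2015), 2851; J. Novak, *On the complex asymptotics of the HCIZ and BGW integrals*, arXiv:2006.04304.

[9] J. Bun, J.-P. Bouchaud, S. Majumdar and M. Potters, Phys. Rev. Lett. 113 (2014), 070201; A. Maillard and J.-C. Mourrat, *Efficient computation of the asymptotics of extensive-rank HCIZ integrals*, arXiv:2609.07771.

[10] D. Gross and A. Matytsin, Nucl. Phys. B437 (1995), 541; S. Delvaux and A. Kuijlaars, *A phase transition for nonintersecting Brownian motions, and the Painlevé II equation*, Int. Math. Res. Not. (2009).

[11] M. Rösler, *Dunkl operators: theory and applications*, Lecture Notes in Math. 1817 (2003); M. de Jeu, Trans. Amer. Math. Soc. 358 (2006), 4225.

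[12] M. Rösler and M. de Jeu, *Asymptotic analysis for the Dunkl kernel*, J. Approx. Theory 119 (2002), 110.

[13] M. Jimbo, T. Miwa, Y. Môri and M. Sato, Physica D1 (1980), 80; J. Harnad, Commun. Math. Phys. 166 (1994), 337.

[14] A. Máté, P. Nevai and T. Zaslavsky, Trans. Amer. Math. Soc. 287 (1985), 495.
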